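\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\title{Balanced tree sets with arbitrary frequencies\\ on four letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every probability vector on $k\le 4$ letters is the frequency vector of a uniformly recurrent acyclic set whose discrepancy is bounded by an absolute constant. When the frequencies are rationally independent, this set is a tree set and its factor complexity $(k-1)n+1$ is the least possible. No Diophantine condition is needed. As a consequence, every minimal translation of the three-dimensional torus is a factor of a shift of complexity $3n+1$ in which all cylinders are bounded remainder sets.
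\end{abstract}
\paragraph{AMS-Classification-Numbers} 68R15, 37B10, 11J70
\tableofcontents

\section{Introduction}
Sturmian words have three properties at once. They exist for every irrational slope, their factor complexity is minimal, and they are balanced. The search for words with these properties on $k\ge3$ letters goes back to Rauzy~\cite{Rauzy}. It is formulated, with linear complexity, in~\cite{BertheLabbe}. By a theorem of Tijdeman~\cite{Tijdeman}, a word with rationally independent letter frequencies has complexity at least $(k-1)n+1$. When this bound is reached, the factors of the word form a tree set in the sense of~\cite{Acyclic} (see~\cite{Andrieu}). The optimal form of the problem is thus whether a balanced tree set can have arbitrary rationally independent frequencies.

The two classical families of tree sets do not answer this question. Arnoux--Rauzy sets~\cite{ArnouxRauzy} have their frequencies in a null set and need not be balanced~\cite{CFZ}. Interval exchange sets reach all these frequencies but are typically unbalanced~\cite{Kesten,Zorich}. On three letters, balanced words of complexity $2n+1$ were obtained in~\cite{CLL} for almost every frequency vector, with a constant depending on the vector, and almost all of them code toral translations~\cite{BST,Fogg}. On four letters, almost every vector is treated in~\cite{BST} by Brun's algorithm, without the minimal complexity. These results rely on Lyapunov exponents and therefore leave out a null set of vectors.

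Our main result solves the problem on at most four letters, for every frequency vector and with a single constant (Theorem~\ref{balance}, referred to as the Balance Theorem). The constant is not explicit. We do not treat five or more letters. Nor do we prove that the resulting factor map onto the torus (Corollary~\ref{torus}) is almost everywhere one-to-one.

Instead of following a fixed continued fraction algorithm, we use a choice which is always available. When the Rauzy graph reaches a bispecial word with two extensions on each side, there are in general two ways to continue which respect the frequencies and keep the extension graph a tree. We show that these choices can be made so that the discrepancy of the cycles of the graph is halved, at a bounded cost (Theorem~\ref{contraction}, referred to as the Contraction Theorem). When all frequencies in the graph are comparable, this comes from a sequence of nested triangles attached to a torus with three marked points. Otherwise the rare edges can be routed at will, and we use them to make the cycles small one after the other.

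The splitting operation is that of train tracks~\cite{PennerHarer}, used here without a fixed surface. For Rauzy graphs it goes back to~\cite{ArnouxRauzy}, and it is related to the $S$-adic description of tree sets in~\cite{GheeraertLeroy}. The induction on the rank is in the spirit of~\cite{FergusonForcade}, and Lemma~\ref{tighten} uses the uncrossing argument of splitting-off theorems~\cite{Lovasz}.

The plan is as follows. Section~\ref{prelim} recalls the definitions and states the Balance Theorem. Section~\ref{tracks} introduces tracks and states the Contraction Theorem. Section~\ref{toral} studies tracks drawn on a torus, and Section~\ref{infinitesimal} studies tracks with edges of infinitesimal weight. We prove the Contraction Theorem in Section~\ref{proofcontraction} and the main results in Section~\ref{main}.

\section{Preliminaries}\label{prelim}
In this section we recall three known facts and state our main results.

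Let $S$ be a factorial and biextendable set of words. The \emph{extension graph} of $w\in S$ is the bipartite graph whose edges are the pairs of letters $(a,b)$ with $awb\in S$. The set $S$ is \emph{acyclic} if all these graphs are acyclic, and a \emph{tree set} if they are all trees. Let $p(n)$ be the number of words of length $n$ in $S$. We use the following results.
\begin{enumerate}
\item[(a)] An acyclic set on $k$ letters satisfies $p(n)\le(k-1)n+1$, with equality for all $n$ only if it is a tree set. Indeed, the second difference of $p$ is the sum, over the words of length $n$, of $1$ minus the number of components of the extension graph~\cite[Sections 2.4 and 3.1]{Acyclic}.
\item[(b)] The decoding of an acyclic set by a finite bifix code is acyclic if it is biextendable~\cite[Theorem 3.11]{Acyclic}.
\item[(c)] An infinite word whose $k$ letters have rationally independent frequencies satisfies $p(n)\ge(k-1)n+1$~\cite{Tijdeman}.
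\end{enumerate}

\begin{theorem}[Balance Theorem]\label{balance}
There is a constant $C$ with the following property. For every probability vector $\alpha$ on $k\le4$ letters, there is a uniformly recurrent acyclic set $S$ such that
\[
\bigl|\,|w|_a-\alpha_a|w|\,\bigr|\le C
\]
for every $w\in S$ and every letter $a$. If the coordinates of $\alpha$ are rationally independent, then $S$ is a tree set, of complexity $(k-1)n+1$.
\end{theorem}

\begin{corollary}\label{torus}
Every minimal translation of $\R^3/\Z^3$ is a topological factor of a minimal shift of complexity $3n+1$ whose language is a tree set and whose cylinders are bounded remainder sets.
\end{corollary}

\section{Tracks}\label{tracks}
We define here tracks and their splits. We show that splits produce acyclic sets (Lemma~\ref{acyclic}), and we state the Contraction Theorem.

\subsection{Splits}
A \emph{track} is a finite strongly connected directed multigraph $G$ in which every vertex is a \emph{merge} (two incoming edges, one outgoing) or a \emph{fork} (one incoming edge, two outgoing). Its \emph{rank} is its first Betti number. All our tracks have rank at most $4$, hence at most $9$ edges. Paths and cycles are directed unless otherwise stated.

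A track comes with a \emph{flow} $\lambda$, which gives a positive \emph{weight} to each edge and is conserved at each vertex. We write $|\lambda|$ for the largest weight. An edge is \emph{large} if it goes from a merge to a fork. Every path from a merge to a fork contains a large edge, and an edge of maximal weight is large.

Let $e$ be large, with incoming edges $x,x'$ and outgoing edges $y,y'$. There are two \emph{matchings} of the former with the latter. Consider the one which deletes $e$ and glues $x$ to $y$ and $x'$ to $y'$. It is a \emph{tie} if $\lambda(x)=\lambda(y)$, and it is \emph{separating} if it disconnects the graph. A separating matching is a tie, and at most one of the two matchings is separating.

If there is no tie, say $\lambda(x)<\lambda(y)$, we add an edge of weight $\lambda(y)-\lambda(x)$, the \emph{diagonal}, from the junction $x'y'$ to the junction $xy$. The result is a track $G'$ of the same rank, called a \emph{split} of $G$. We map $G'$ to $G$ by $x\mapsto xe$ and $x'\mapsto x'e$, the diagonal going to an empty path and the other edges to themselves. Iterating, we obtain the \emph{descendants} of $G$, each with a map $\pi$ to $G$.

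The flow is \emph{regular} if no descendant has a nonseparating tie. This holds if the weights span a $\Q$-vector space whose dimension is the rank. Indeed this condition is preserved by splits, and for a nonseparating matching $\lambda(x)-\lambda(y)$ is a nonzero rational linear form in the flow.

We view paths as words on the alphabet of edges.

\begin{lemma}\label{acyclic}
Let $G'$ be a split of $G$ at $e$, let $X'$ be a set of bi-infinite paths of $G'$ and let $X=\pi(X')$. The extension graph of $e$ in $X$ has at most three edges. The other nonempty bispecial paths of $X$ correspond bijectively to those of $X'$, with their occurrences and their extension graphs. In particular, the image of a simple cycle of a descendant of $G$ is a periodic path whose factors form an acyclic set.
\end{lemma}
\begin{proof}
Contracting $e$ in $G$ or the diagonal in $G'$ gives the same graph, with a vertex $v$ of degree four. The first contraction only changes the bispecial path $e$ into the empty path at $v$. In $G'$, the edge $y'$ is always preceded by $x'$, while $y$ is preceded by $x$ or by the diagonal, itself preceded by $x'$. The situation on the right is symmetric. Hence the second contraction only creates one bispecial path, the empty path at $v$, and its extensions are among $(x,y)$, $(x',y)$, $(x',y')$. The last assertion follows by induction.
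\end{proof}

\subsection{Roses}
A \emph{rose} is a track with a single large edge, its \emph{trunk}. The trunk is followed by a binary tree of forks, then by some edges called \emph{letters}, then by a binary tree of merges leading back to the trunk.

\begin{lemma}\label{progress}
In an infinite sequence of splits, every edge is eventually split. Consequently, any edge of a regular track is the trunk of a rose descending from it.
\end{lemma}
\begin{proof}
Suppose that $x$ is never split. Consider a split at an edge which follows $x$. Either $x$ is the lighter edge of its matched pair, and the sum of all weights drops by at least $\lambda(x)$. Or $x$ now ends at a fork, which takes part in no further split. So the terminal vertex of $x$ takes part in finitely many splits, and so does its initial vertex by symmetry. From some time on, the edges adjacent to $x$ are thus never split. By connectedness the sequence is finite. For the second assertion, split the other large edges as long as there is one.
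\end{proof}

A rose with four letters is \emph{good} if the following holds. Whenever $U$ and $V$ are the sets of letters of a subtree of forks and of a subtree of merges, and $U\cap V$ has at least two elements, $U\cup V$ contains all the letters. In a good rose, the edges used only by a proper subset of the letters contain no undirected cycle.

\subsection{Operations on a cycle}
Let $c$ be a simple cycle. The other edges entering or leaving $c$ do so at its \emph{ends}, called respectively \emph{heads} and \emph{tails}. Consider a large edge $e$ of $c$, going from a head $x$ to a tail $y$.

The matching of $x$ with $y$ is a \emph{join}. It keeps $c$ and replaces $x,y$ by one end of weight $|\lambda(x)-\lambda(y)|$. The other matching is a \emph{crossing}. If $\lambda(x)+\lambda(y)<\lambda(e)$, it keeps $c$ and exchanges the positions of $x$ and $y$ on it. When $c$ is much heavier than its ends, crossings can thus bring any head in front of any tail. In a \emph{turn}, every head crosses every tail once. A turn restores the track, appends a copy of $c$ to the image of each head, and lowers the weights on $c$ by the total weight of the heads.

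A \emph{curl} is a cycle with one head and one tail, necessarily of the same weight $w$. To \emph{exhaust} it is to cross them repeatedly. The last crossing replaces $c$ by a \emph{bigon}, that is, by two parallel edges from a fork to a merge. These two branches differ by $c$ in homology. Their weights are $r$ and $w-r$, where $r$ is the residue modulo $w$ of the weights on $c$.

\subsection{The Contraction Theorem}
A \emph{cocycle} is a map $u$ from the edges to $\R^4$ such that
\begin{equation}\label{mean}
\sum_e\lambda(e)u(e)=0 .
\end{equation}
We extend it additively to paths and call $u(p)$ the \emph{value} of $p$. Two cocycles are equivalent if they differ by the coboundary of a function $g$ on the vertices. The \emph{size} of $u$ is the least maximum norm of an equivalent cocycle.

For the induction we set aside a set $F$ of edges which will not be split. We let $K$ be the subgraph formed by the other edges. Let $G'$ be a descendant of $G$ and let $u'$ differ from $u\circ\pi$ by the coboundary of $g$. This \emph{passage} has \emph{cost} at most $c$ if $|g|\le c$ and if $|u(p)|\le c$ for every path $p$ of $K$ which is a factor of the image of an edge of $G'$. By induction from the last one, successive passages of costs $c_i$ compose to a passage of cost at most $4\sum c_i$. The values on $F$ change by $O(c)$.

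\begin{example}
If two curls of large weight and of nonzero values are linked by a tiny flow, the cycles of all late descendants wind many times around each of them. The cost is then large. Such tracks occur in the coding of a nearly rational rotation by several intervals, and we have to avoid them.
\end{example}

We say that $(G,F)$ is \emph{tight} if the edges of $K$ of weight at least $|\lambda|/100$ form a connected subgraph containing all vertices of $K$. It is \emph{admissible} if it is tight, or if $F=\emptyset$ and $G$ is a good rose.

\begin{theorem}[Contraction Theorem]\label{contraction}
For $\rho\in\{2,3,4\}$ there is a constant $C$ with the following property. Let $(G,F)$ be admissible, with a regular flow and with $K$ of rank $\rho$. Let $u$ be a cocycle and $\eta\ge0$ be such that
\[
|u|\le1\text{ on }K,\qquad \lambda(f)(1+|u(f)|)\le\eta\text{ for }f\in F,\qquad |\lambda|\ge C\eta .
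\]
Then there is a passage of cost at most $C$ to an admissible $(G',F)$ with $|\lambda'|\ge\eta$, such that either $|u'|\le1/2$ on $K'$, or some edge of $K'$ has weight at most $C\eta$.
\end{theorem}

When $F=\emptyset$, which is the case for $\rho=4$, we take $\eta=0$. The second alternative is then impossible.

\section{Toral tracks}\label{toral}
In this section we study tracks drawn on a torus. The main result is Proposition~\ref{structure}, which exhibits two disjoint cycles whose values are under control.

\subsection{Toral structures}
A \emph{toral structure} on a track $G$ of rank $\rho$ is a flat torus $T=\R^2/\Lambda$ with $\rho-1$ disjoint vertical slits, subject to the following condition. From each end of a slit, draw horizontal segments on both sides until they meet a slit. The resulting rectangles are the edges of $G$, glued as in $G$, and their widths are the weights. The lower ends of the slits are the forks and the upper ends are the merges.

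A cocycle is then defined on the closed curves avoiding the slits. Let $d_i$ be its value on a small positive loop around the $i$th slit. We call $P=\sum|d_i|$ the \emph{perimeter}.

\begin{lemma}\label{existence}
Every rose has a toral structure. A track of rank $2$ with two bigons inserted in its edges has a toral structure of perimeter $|a|+|c|+\min(|a+c|,|a-c|)$, where $a$ and $c$ are the differences of the values of their branches.
\end{lemma}
\begin{proof}
Up to reversal, four leaves have three cyclic orders, and a binary tree can be drawn in the plane with two of them. Once the order is chosen, the root can be placed in two different gaps. So the two trees of a rose can be drawn with the same cyclic order and with their roots in different gaps. The same is true with fewer letters. The letters are then exchanged by a rotation, and we take its suspension. Finally, a bigon is a short slit inside a rectangle, and we may choose which branch is on the left.
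\end{proof}

If all slits grow at the same speed, the track undergoes a sequence of splits, called \emph{planar}. A tie occurs when two ends of slits meet, and it is not separating, since otherwise $G$ would lie in an annulus. In the rest of this section we assume that this never happens, as is the case for a regular flow. The vertical direction is then irrational.

Mark a point $z_i$ in the $i$th slit, at a generic height. For $L$ large, the slits of length $L$ centered at the $z_i$ define a planar descendant of $G$. Indeed, it is obtained by a long growth followed by extensions of bounded length. During these extensions, an upper end could only overtake another one in an adjacent slit at bounded vertical offset, and similarly for lower ends. But adjacent long slits are arbitrarily close, and no two lifts of marked points are on the same vertical line.

For a closed curve or a vector $c$, let $x(c)$ be its horizontal displacement. If $c\in\Lambda$ is primitive, the marked points divide the closed geodesics of class $c$ into $\rho-1$ cylinders. The values of $u$ on consecutive cylinders differ by the $\pm d_i$.

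\begin{lemma}\label{average}
There is a vector $\theta$ such that the mean value of $u$ on the closed geodesics of class $c$ is $\theta\,x(c)$.
\end{lemma}
\begin{proof}
Represent $u$ by a closed $1$-form $\omega$ with integrable singularities at the $z_i$. The mean value is the average of $\omega(c)$ over $T$, which is linear in $c$. It vanishes on the vertical direction by~\eqref{mean}.
\end{proof}

\subsection{Empty rectangles}
Let $c_k=(x_k,y_k)$ be the convergents of the vertical direction in $\Lambda$. The $y_k$ increase, the $x_k$ alternate in sign and tend to $0$, and $(c_k,c_{k+1})$ is a basis of $\Lambda$. Let $R_k$ be the open rectangle with diagonal $[0,c_k]$. A pair of marked points is \emph{bad} at $k$ if their difference is in $R_k+\Lambda$. This is a symmetric relation. A marked point is \emph{free} at $k$ if it belongs to no bad pair.

\begin{lemma}\label{free}
No pair is bad at both $k$ and $k+1$. Hence there is a free point at $k$ or at $k+1$.
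\end{lemma}
\begin{proof}
Assume $x_k>0>x_{k+1}$. Otherwise reflect the torus. A pair which is bad twice gives a vector $mc_k+nc_{k+1}=(x,y)$ with $x_{k+1}-x_k<x<0$ and $-y_k<y<y_{k+1}$. If $n\ge1$, the bound on $y$ gives $m\le-1$, so $x\le x_{k+1}-x_k$. If $n\le0$, then $x<0$ gives $m\le-1$, so $y\le-y_k$. Both are impossible. Since there are at most three pairs, at most one is bad at one of the two indices. With only two points, none is.
\end{proof}

A \emph{necklace} is a cycle with two bigons inserted in it.

\begin{proposition}\label{structure}
Let $\rho\ge3$ and let $z_i$ be free at a large index $k$. Let $\alpha,\beta$ be closed geodesics of class $c_k$ on either side of $z_i$.
\begin{enumerate}
\item[\rm(i)] If $\rho=3$, some planar descendant is a necklace whose bigons have the classes $\alpha$ and $\beta$.
\item[\rm(ii)] If $\rho=4$ and the flow is regular, some descendant is a track of rank $2$ with two bigons inserted, of classes $\alpha$ and $\beta$.
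\item[\rm(iii)] If $\rho=4$, some planar descendant is a good rose of size $O(P+|\theta x_k|)$, with an absolute constant.
\end{enumerate}
\end{proposition}
\begin{proof}
Take slits of length slightly more than $y_k$. Let $f_i$ be the flat rectangle of width $|x_k|$ between the $i$th slit and its translate by $c_k$. The complement of this slit and of $f_i$ is an annulus, swept by horizontal segments in time $y_k$. The $j$th slit meets $f_i$ exactly when the pair $\{z_i,z_j\}$ is bad. Otherwise it lies in the annulus, and it meets all its horizontal segments because it is longer than $y_k$.

Since $z_i$ is free, $f_i$ is an edge, and it is the only edge with the $i$th slit on both sides. The edges along the two boundaries of the annulus therefore form two disjoint simple cycles. They are homotopic to $\alpha$ and $\beta$, since $z_i+R_k$ contains no marked point.

If no pair is bad, this applies to each slit, and the track consists of $\rho-1$ curls in series. Exhausting $\alpha$ and $\beta$ is done by planar splits and gives (i) or (ii).

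Suppose that the other two points form a bad pair. Then no edge has one of their slits on both sides, by the first paragraph. So the track without $f_i$ has no bridge. Being cubic with four vertices, it consists of $\alpha$, $\beta$ and two edges between them. Thus $\alpha$ and $\beta$ have three ends each. One join turns each of them into a curl, which we exhaust. This proves (ii).

For (iii), make planar splits at all large edges except $f_i$. By Lemma~\ref{progress} we obtain a rose with trunk $f_i$. The first return map of the vertical flow to $f_i$ is a rotation with two towers, of heights $y_{k+1}$ and $y_{k+1}+y_k$. The letters $1,2,3,4$, from left to right, are separated by the three leaves which hit the lower ends of the slits. The forks occur in the order of these hits. The $i$th slit is hit last, since the other two lie between successive passages through $f_i$. The same holds for the merges, reading downwards.

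If the other two slits are in different towers, every nontrivial subtree of forks contains $\{2,3\}$ and every nontrivial subtree of merges contains $\{4,1\}$. If they are in the same tower, say $\{1,2,3\}$, they are met in opposite orders upwards and downwards. The two trees are then $1(2(34))$ and $((41)2)3$, or $(12)(34)$ and $(41)(23)$. In all cases the rose is good.

Finally, divide horizontal lengths by $|x_k|$ and vertical lengths by $y_{k+1}$. The lattice then stays in a compact family. Each letter is a vertical segment closed by a horizontal one, both of bounded length. So it differs from a closed geodesic of the same class by a bounded number of loops around the $z_j$. We conclude by Lemma~\ref{average}.
\end{proof}

\begin{corollary}\label{lowrank}
A regular track of rank $2$ or $3$ has tight descendants of arbitrarily small size. They can be chosen so that every edge of the initial track has been split.
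\end{corollary}
\begin{proof}
By Lemmas~\ref{progress} and~\ref{existence}, we may assume that every edge has been split and that the track is toral. In rank $2$, all tracks are tight and $u=\theta x$ on cycles, so the size tends to $0$ along the planar splits. In rank $3$, the values of $\alpha$ and $\beta$ differ by $\pm d_1$ and have a weighted mean close to $0$. The necklace is tight, and its size is $O(|d_1|)+o(1)$ by~\eqref{mean}. It has a toral structure in which either bigon is a slit. Choosing the smaller one, we replace $|d_1|$ by at most $|d_1|/2+o(1)$, and we iterate.
\end{proof}

\section{Infinitesimal weights}\label{infinitesimal}
The Contraction Theorem will be proved by compactness. We collect here the operations used on the limit objects.

We work in an ultrapower of $\R$ (see~\cite{Goldblatt}). Flows and cocycles are now hyperreal, flows are regular, and a sequence of splits may have hyperinteger length. The word \emph{finite} means standard finite. We write $a\ll b$ if $a/b$ is infinitesimal, $a\lesssim b$ if $a/b$ is limited, and $a\asymp b$ if $a\lesssim b\lesssim a$. A vector is \emph{null} if it is infinitesimal. The cocycle is limited on $K$, and a passage is \emph{cheap} if its cost is limited. Finite sequences of splits are cheap.

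\subsection{Heavy and light edges}
An edge is \emph{heavy} if its weight is $\asymp|\lambda|$, and \emph{light} otherwise. Edges of $F$ will be light. Let $H$ be the subgraph of heavy edges, and let $\bar\lambda$ be the standard part of $\lambda/|\lambda|$. If $H$ is connected, it is a cycle or, after erasing the vertices of degree two, a track with the real flow $\bar\lambda$. The light edges are attached to it by \emph{light ends}. A \emph{chord} is a light edge with both extremities on $H$.

We say that $(G,F)$ is \emph{tidy} if $H$ is connected and contains all vertices of $K$. It is \emph{sound} if it is tidy, or if $F=\emptyset$, $H$ is connected and the light edges contain no undirected cycle. Admissible tracks are sound.

\begin{lemma}\label{follow}
Let $H$ be connected. A finite sequence of splits of $(H,\bar\lambda)$ can be realized by finitely many splits of $G$, preserving tidiness and soundness. We may allow nonseparating ties of $H$, each of which creates a chord. Each light end in the way is moved into a branch of our choice. The cost outside the light edges is at most a constant times the cost of the sequence on $H$ plus the norm of $u$ on $H$.

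Suppose that there is no tie, that the heavier branch is always chosen, and that the final track $H'$ is tight. Then every end which has been moved lies on an edge of weight at least $|\bar\lambda'|/200$.
\end{lemma}
\begin{proof}
To split a large edge of $H$, first cross the light ends lying on it until all tails precede all heads. Then split so as to move each head through the fork, and each tail through the merge, into the chosen branch. Then make the required split. For a tie of $H$, the matching is nonseparating in $G$, and the diagonal is light.

A light head only moves ahead of a merge of $H$. By induction, the path that it has travelled is a factor of the image of an edge of $H'$. This gives the cost.

Finally, the largest weight at a given merge or fork never increases along a sequence of splits. So each large edge which has been split had weight at least $|\bar\lambda'|/100$, and its heavier branches had at least half of this weight.
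\end{proof}

A tie as above is called a \emph{birth}. It lowers the rank of $H$. After finitely many births, $H$ is a cycle or $(H,\bar\lambda)$ is regular.

\begin{lemma}\label{tighten}
If $H$ is connected, finitely many splits of heavy edges lead to a track in which the edges of weight at least $|\lambda|/100$ form a connected subgraph containing all vertices of $H$. If this already holds with $t$ in place of $100$, the number of splits is bounded in terms of $t$.
\end{lemma}
\begin{proof}
We use the standard weights. Let $\kappa>0$ be the least flow leaving a nonempty proper set of vertices of $H$. We claim that if a heaviest edge $e$ has weight more than $4\kappa$, one of its matchings keeps all these flows at least $\kappa$.

Delete $e$ and its extremities, leaving four terminals. Let $d(X)$ be the total weight of the edges crossing the boundary of a set $X$, in both directions. If both matchings fail, there are sets $X,Y$ with $d(X),d(Y)<2\kappa$ which divide the terminals according to the two matchings. Each of the four regions determined by $X$ and $Y$ contains one terminal. By conservation, its boundary has at least the weight of this terminal. Hence $2\bar\lambda(e)\le2d(X)+2d(Y)<8\kappa$, and the claim follows.

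We split in this way as long as possible. The edges of weight at least $\kappa/9$ always form a strongly connected subgraph $H_0$ containing all vertices of $H$. So we are done when the largest weight is at most $4\kappa$. We are also done if $H_0$ is a cycle, since its weights are then comparable within a factor $2$. Otherwise, each split either lowers the sum of the weights by at least $\kappa/9$, or is a crossing of two ends on an edge of $H_0$. The number of consecutive crossings is bounded, so the process stops.
\end{proof}

\subsection{Dissolving and separating cycles}\label{operations}
We will often rescale the flow so that a given light edge has weight $1$. An edge is then \emph{thick}, \emph{medium} or \emph{thin} according as its weight is $\gg1$, $\asymp1$ or $\ll1$.

\paragraph{Dissolving.} Suppose that the thick edges form a single cycle $c$, with some medium ends. To \emph{dissolve} $c$ is to make joins, possibly separated by turns, until $c$ is a curl with medium ends, and then to exhaust it. We obey two rules.
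\begin{enumerate}
\item[1.] Two thin ends are never joined.
\item[2.] Two medium ends in the same component of the graph of medium edges are joined only if there is no other component.
\end{enumerate}
By conservation, each component has a medium head and a medium tail. So the rules can be followed, whichever end we wish to remove next, and no join is separating. In the end the medium edges are the heavy ones. They form a connected graph containing every new vertex. The number of turns is $O(\lambda(c))$, so dissolving is cheap if $\lambda(c)|u(c)|$ is limited.

\paragraph{Separating.} Suppose that $H$ is regular of rank $2$, or that $H$ is a cycle with a thick chord. There are then two thick simple cycles $a,b$. We can distribute the medium and thin ends between them as we please, and then make $a$ and $b$ disjoint, provided that some edge is left going from one to the other.

In the first case, follow the splits of $H$, sending all ends to the heavier branch, until they all lie on the large edge. Then send them to the chosen branches and use the matching which is separating in $H$. In the second case, let $a$ be the cycle through the chord. Join the chosen ends to the ends of the chord, and then join the two ends of the chord to each other. In both cases the last diagonal carries the net flow of the other edges between $a$ and $b$.

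\section{Proof of the Contraction Theorem}\label{proofcontraction}
We argue by induction on $\rho$. We first treat the case where $K$ has a light edge (Proposition~\ref{degenerate}). We then deduce the analogue of Corollary~\ref{lowrank} in rank $4$ (Proposition~\ref{rankfour}), and we conclude.

Fix $\rho$ and assume the theorem for smaller ranks. We consider a hyperreal $(G,F)$ with $K$ of rank $\rho$, with $u$ limited on $K$, and with $\lambda(f)(1+|u(f)|)\le\eta\ll|\lambda|$ for $f\in F$. We say that we \emph{win} if a cheap passage leads to an admissible track with $|\lambda'|\gg\eta$, in which either $|u'|\le1/2$ on $K'$ or some edge of $K'$ has weight $\lesssim\eta$.

By Lemma~\ref{tighten}, we win as soon as we reach a tidy track in which $u$ is null on $K$, or in which some edge of $K$ has weight $\lesssim\eta$. We may therefore assume that the latter never happens. The contribution of $F$ to~\eqref{mean} is then negligible, and its ends are simply moved like the other light ends.

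\subsection{The degenerate case}
\begin{proposition}\label{degenerate}
If $(G,F)$ is sound and $K$ has a light edge, then we win.
\end{proposition}

The proof uses six lemmas. All passages in them are cheap. A sound track is \emph{prepared} if $u$ is null on $H$. Its \emph{null part} $N$ is then the union of $H$ and of the chords of $K$ of null value. The other edges of $K$ are \emph{live}. Our aim is to enlarge $N$.

\begin{lemma}\label{prepare}
Under the hypotheses of Proposition~\ref{degenerate}, we can reach a prepared track. If the weights $\bar\lambda$ are not all commensurable, its null part has rank at least $2$.
\end{lemma}
\begin{proof}
After births, $H$ is a cycle or is regular. In the first case its value is null by~\eqref{mean}, and the weights $\bar\lambda$ are commensurable.

In the second case, $H$ has rank less than $\rho$, and we make it tight by Lemma~\ref{tighten}. Apply the Contraction Theorem $i$ times to the real track $H$, with $F=\emptyset$, and follow these splits by Lemma~\ref{follow}, using the heavier branches. The cost is bounded independently of $i$, and the values on the descendant $H'$ are $O(2^{-i})$. All vertices of $H'$, including the light ends, are connected by edges whose weights are at least a fixed fraction of $|\lambda'|$. The former light edges have weights at most $|\lambda'|/i$. By overspill all this holds for some infinite $i$. The null part then contains $H'$.
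\end{proof}

\begin{lemma}\label{defect}
From a prepared track whose null part is a cycle, we can reach a prepared track whose null part has rank at least $2$.
\end{lemma}
\begin{proof}
Let $c$ be this cycle and give weight $1$ to the heaviest live edge. By~\eqref{mean}, $\lambda(c)|u(c)|$ is limited, so we can dissolve $c$. Fix the sequence of joins. Let $W_0,\dots,W_s$ be the successive total weights of the heads. An extra turn after the $i$th join lowers the weight of $c$ by $W_i$ and leaves the graph unchanged.

The weight of each end is an integer combination of the $W_i$. So is the weight of each light edge of $K$, since these edges form a forest. Hence the standard parts of the $W_i$ generate the group $M$ generated by the standard parts of the medium weights. By extra turns we can thus add any element of $M$, modulo $W_s$ and up to an infinitesimal, to the weight of a branch of the final bigon.

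If $M$ is dense, overspill allows us to make this branch th. The weights $\bar\lambda$ are then not all commensurable, and Lemma~\ref{prepare} applies.

Otherwise we rescale so that $M=\Z$, and we arrange that one branch has standard weight $r\in[0,1)$. Call it \emph{blue}, and call the other branch \emph{red}. Identifying the two, we obtain from the heavy part a track or a cycle $Q$, with coprime integer weights. Split $Q$ by nonseparating matchings, allowing ties, until it is a cycle. The image $\Gamma$ of this cycle is a primitive closed path of $Q$ which uses each edge as many times as its weight. It is acyclic by Lemma~\ref{acyclic}. Let $\Gamma'$ be obtained from $\Gamma$ by changing one red passage into blue. Both values are null, by~\eqref{mean} and because $u(c)$ is null.

If $r=0$, follow the splits of $Q$, moving the two ends of the blue edge along $\Gamma$. In the end $H$ is the cycle $\Gamma$, and the blue edge is a chord of null value.

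If $r>0$, the standard flow is $(1-r)\Gamma+r\Gamma'$. The blue edge occurs once in $\Gamma'$, so the two periodic paths together never use all four extensions of a path. Each large edge of $H$ thus has a matching which preserves both paths. We make these splits as long as one of them is nonseparating. This ends, since the paths get shorter.

Consider then a large edge $e$ of $H$. By Lemma~\ref{acyclic}, it comes from a path $w$ with a single extension $(x,y)$ in $\Gamma$ and a single extension $(x',y')$ in $\Gamma'$, where $x\ne x'$ and $y\ne y'$. One of $x',y'$ is blue, since $x'wy'$ does not occur in $\Gamma$. If only one were, changing it to red would give a second extension in $\Gamma$. So both are blue, and $w$ is a full period minus one edge. As $\Gamma$ is primitive, both paths go through $e$ exactly once.

A closed path which is not simple goes at least twice through some large edge. Hence $\Gamma$ and $\Gamma'$ are now simple cycles. They share only the edge $e$, so $H$ has rank $2$ and $u$ is null on it.
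\end{proof}

In a prepared track with live edges, we now give weight $1$ to the heaviest live edge. We say that the track is \emph{ready} if $H$ is a cycle or is regular, and if the sum of the $\lambda(e)|u(e)|$ over $N$ is limited. The heavy edges are thick. In a ready track it is cheap to dissolve a cycle of $N$, or to exhaust it with a medium flow.

\begin{lemma}\label{wait}
From a prepared track we can reach a ready one with the same live edges, whose values have changed by null vectors.
\end{lemma}
\begin{proof}
Let $F'$ consist of $F$ and the live edges, and let $K'=N$. By Lemma~\ref{tighten} we may assume $(G,F')$ tight. We maintain an infinitesimal bound $s$ for $|u|$ on $K'$, and a limited $D\ge1$ such that $\lambda(f)(s+|u(f)|)\le D$ on $F'$.

While $|\lambda|\ge CD/s$, apply the Contraction Theorem to $u/s$, with $\eta=D/s$. In the first alternative, halve $s$. In the second, multiply $s$ by a constant and let $e$ be the edge of weight $O(D/s)$. If $|\lambda|\le100\lambda(e)$, we stop. Otherwise $K'-e$ is still tight, and we move $e$ to $F'$, enlarging $D$. This happens at most twice. We also stop if $K'$ is a cycle.

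The costs decrease geometrically. Their sum is null, and the values on $F'$ change in total by $O(s)$ from any time on, so that $D$ can be kept limited. At the end $|\lambda|\gg1$. Either $|\lambda|\lesssim1/s$, and the sum of the $\lambda(e)|u(e)|$ is limited. Or $K'$ is a cycle, and this follows from~\eqref{mean} once its value is put on a single edge. Finally we make all possible births.
\end{proof}

\begin{lemma}\label{absorb}
Consider a ready track.
\begin{enumerate}
\item[\rm(i)] If the medium live edges form a single path, we can reach a prepared track whose null part has larger rank. The thin live chords keep their values, up to null vectors.
\item[\rm(ii)] Suppose that at least two live edges are medium, and that all live edges are chords with values $\pm\theta$ up to null vectors. Then we can reach a prepared track with fewer live edges. If more than one is left, they are still chords with values $\pm\theta$.
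\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1.} Suppose first that $H$ is a cycle $c$ without thick chord, and that the medium live edges or paths all have the same value $\theta$. Call their heads \emph{marked}. We dissolve $c$ as follows. First join all the unmarked heads. Then make $n$ turns, until the weight of $c$ is limited but large enough for the remaining joins. Then finish. By~\eqref{mean}, $\theta+nu(c)$ is null. So the turns cancel the value of each marked head, and the new heavy part is null. The other chords keep their values, since their heads were joined before the turns and their tails after the turns or to unmarked heads. We may also use tails instead of heads.

\emph{Step 2.} We prove (i). Let $f$ be the medium live path. As long as $N$ has two independent thick cycles, we turn one of them into a curl carrying the flow of $f$, and we exhaust it. This only inserts a bigon with null difference in $f$ and changes the value of $f$ by a limited vector. In the end Step~1 applies.

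If $H$ has rank at most $2$, the curl is obtained by separating, with the head of $f$ alone on $a$.

If $H$ has rank $3$, then $f$ is the only light edge. By Lemma~\ref{progress} we make $H$ a rose with the head of $f$ on the trunk. If the same letter is a child of the root in both trees, we send the head of $f$ to the side not containing its tail, and we use the matching which is separating in $H$. This gives the curl. Otherwise, one split at the trunk turns these two letters into disjoint curls of $H$. We send the head of $f$ to one which does not contain its tail, and we join the two heavy ends of this curl. After births we are back to the previous case.

\emph{Step 3.} We prove (ii) when $H$ is a cycle without thick chord. If two medium live edges have opposite values, join the head of one to the tail of the other. The flow going through both has null value, and a single end remains, with value $\pm\theta$. If this end is medium and there is a third medium live edge of opposite value, join it in the same way. The medium live ends left can then be taken all heads or all tails, with the same value. We apply Step~1. Each preliminary join leaves at most one thin live edge in place of two medium ones.

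\emph{Step 4.} In the remaining case of (ii), $N$ has rank $2$ with two thick cycles, and there are two live edges $f_1,f_2$, both medium.

If they have the same value, separate $a$ and $b$ so that both edges go from $b$ to $a$. On each of the two cycles, turn until the weight is limited, then make one join and exhaust. The two bigons have null differences, and the cycles through $f_1$ and $f_2$ have the same value up to a null vector. This value is null by~\eqref{mean}.

If they have opposite values, say with $\lambda(f_1)>\lambda(f_2)$, let $f_1$ go from $b$ to $a$ and $f_2$ from $a$ to $b$. The diagonal $\delta$ goes from $a$ to $b$. If $\delta$ is medium, join $f_1$ and $f_2$ at once on both cycles, and exhaust these with the flow of $\delta$. The cycle $f_1f_2$ is null, and so is the cycle through $\delta$ by~\eqref{mean}. If $\delta$ is thin, join it to $f_1$ on both cycles and exhaust. The heavy part is null by~\eqref{mean}, and only $\delta$ may be live.
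\end{proof}

\begin{lemma}\label{twoslits}
Let $\rho=4$ and consider a ready track whose null part has rank $2$. We can reach either a prepared track whose null part has rank at least $3$, or a tidy track with a toral structure of null perimeter.
\end{lemma}
\begin{proof}
The live edges form two chords or a tripod, that is, three edges meeting at a light vertex. By Lemma~\ref{absorb}(i) we may assume that they are all medium.

Suppose that $H$ has rank $2$. Separate, with a single live end on $a$, and exhaust the curl $a$. Then dissolve $b$. We obtain a track of rank $2$ with two bigons of null differences, and Lemma~\ref{existence} applies.

Otherwise $H$ is a cycle $c$ with a null chord $g$. If there are two live chords, join the head of the lighter one to the tail of the other. So, up to symmetry, we have a tripod with one head $x$ and two tails $y_1,y_2$. By Lemma~\ref{absorb}(i) again, we may assume that both tails are medium.

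If $\lambda(g)>\lambda(y_2)$, join the head of $g$ to $y_2$ and then to the tail of $g$. This makes a curl, and we conclude as above.

If $\lambda(g)<\lambda(y_2)$, join $x$ to the tail of $g$, the head of $g$ to $y_2$, and $x$ to $y_2$. Then exhaust $c$. We obtain a tidy rose with the following letters: $1$ goes through $g$, $2$ goes directly from $x$ to $y_2$, and $3,4$ are the branches of the bigon. Its trees are $1(2(34))$ and $(34)(12)$. So it is the rotation exchanging $12$ and $34$, and the differences $u(1)-u(2)$ and $u(3)-u(4)$ are null.
\end{proof}

\begin{lemma}\label{run}
From a tidy track of rank $4$ with a toral structure of null perimeter, we either win or reach a prepared track whose live edges are chords with values $\pm\theta'$ for some $\theta'$, up to null vectors.
\end{lemma}
\begin{proof}
Use the standard torus $T$ with widths $\bar\lambda$. Then $H$ is drawn in $T$, and the light edges are arcs whose interiors avoid $H$. On cycles, $u=\theta x$ up to null vectors, by~\eqref{mean}. We follow the planar splits of $H$, including ties. Each light end slides along the side of $H$ to which it is attached. The arcs may come to cross each other, but they never cross $H$.

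We stop as soon as $H$ lies in an annulus. No tie can disconnect $H$ before this. Until then the complementary regions of $H$ are slits, so the values of all simple cycles of $G$ are $O(|\theta|\,|\bar\lambda|)$ up to null vectors. Here $\bar\lambda$ keeps its initial normalization.

Suppose that we stop. The annulus is in the vertical class, so $u$ is null on $H$. Exactly one complementary region of $H$ is an annulus, and each arc crosses its core algebraically $0$, $1$ or $-1$ times. The value of the arc is this number times a fixed vector $\theta'$.

Suppose that we never stop. After the last tie, the planar splits of $H$ go on forever and $|\bar\lambda|$ tends to $0$. If $H=G$, Proposition~\ref{structure}(iii) gives good roses of arbitrarily small size, and we win.

Otherwise, wait until $|\bar\lambda|\le\varepsilon$. From then on, send the light ends to the heavier branches. The images of the edges of $H$ follow vertical leaves, so this costs $O(\varepsilon|\theta|)$. Continue until every edge of $H$ has been split and $H$ has rank $2$ or is a necklace (Proposition~\ref{structure}(i)). By Lemmas~\ref{follow} and~\ref{tighten}, we reach a tight track of size $O(\varepsilon|\theta|)$, and we win.
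\end{proof}

\begin{proof}[Proof of Proposition~\ref{degenerate}]
By Lemma~\ref{prepare} we may assume the track prepared. If there is no live edge, we win. If there is exactly one, Lemmas~\ref{wait} and~\ref{absorb}(i) remove it. By Lemma~\ref{defect}, we are left with the case where $\rho=4$ and the null part has rank $2$.

By Lemmas~\ref{wait}, \ref{twoslits} and~\ref{run}, we then win, or we return to one of the previous cases, or we reach a prepared track whose live edges are chords with values $\pm\theta'$. In the last situation, Lemmas~\ref{wait} and~\ref{absorb} remove the live edges in at most three steps.
\end{proof}

\subsection{Nested triangles}
\begin{proposition}\label{rankfour}
A real regular track of rank $4$ has admissible descendants of arbitrarily small size.
\end{proposition}
\begin{proof}
Suppose that the infimum $m$ of these sizes is positive. Let $P_0$ be the infimum of the perimeters of the toral structures of the descendants. Such structures exist by Lemmas~\ref{progress} and~\ref{existence}.

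In the ultrapower, choose a toral descendant whose perimeter is infinitely close to $P_0$. Choose an index $k$ with a free point, so large that Proposition~\ref{structure} applies from $k$ on and that $\theta x_k$ is null. Let $G_*$ be the good rose of Proposition~\ref{structure}(iii). Its size is $O(P_0)$ up to an infinitesimal. So it is limited, and $P_0>0$.

Suppose that $G_*$, or a track obtained from it by finitely many planar splits, has a light edge. The first such track is sound. Proposition~\ref{degenerate}, applied to $u/m$, gives an admissible descendant of size at most $m/2$. By transfer, this is a contradiction.

So no light edge appears. Divide horizontal lengths by $|x_k|$ and vertical lengths by $y_{k+1}$. Then no two distinct lifts of marked points are at infinitesimal horizontal distance and limited vertical distance. Otherwise their slits would overlap after a limited growth, which takes finitely many splits and creates a light edge.

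By Lemma~\ref{free}, some $z_i$ is free at an index $l\in\{k+1,k+2\}$. By what precedes, the sides of $R_l$ are limited and not infinitesimal. The other marked points are outside the lifts of $z_i+R_l$ and are not infinitely close to their corners. So they are not infinitely close to the diagonal, and the two cylinders of class $c_l$ adjacent to $z_i$ occupy noninfinitesimal fractions of the torus.

Let $A$ and $C$ be the standard parts of the values of these two cylinders, and $B$ that of the third one. The triangle $ABC$ has perimeter $P_0$. By Lemma~\ref{average},
\[
0=w_AA+w_BB+w_CC,\qquad w_A,w_C>0,\quad w_B\ge0,\quad w_A+w_B+w_C=1 .
\]
By Proposition~\ref{structure}(ii) and Lemma~\ref{existence}, some descendant has a perimeter infinitely close to
\[
P_1=|A|+|C|+\min(|A-C|,|A+C|).
\]
Convexity of $z\mapsto|z-A|+|z-C|$ gives
\[
|A|+|C|\le w_B(|B-A|+|B-C|)+(1-w_B)|A-C| .
\]
Hence $P_1<P_0$, unless $B$ lies on the segment $[A,C]$. In that case $A\ne C$ and the origin is interior to this segment. Then $|A+C|<|A-C|$, and again $P_1<P_0$. This contradicts the definition of $P_0$.
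\end{proof}

\begin{proof}[Proof of Theorem~\ref{contraction}]
Suppose that no constant works for $\rho$. Take a counterexample for each integer $C$ and pass to the ultrapower. We obtain an admissible $(G,F)$ with $\eta\ll|\lambda|$, from which we cannot win. By Proposition~\ref{degenerate}, $K$ has no light edge and no birth is possible. Thus $K=H$ and $(H,\bar\lambda)$ is regular.

By Corollary~\ref{lowrank} or Proposition~\ref{rankfour}, $H$ has admissible descendants of arbitrarily small size for the standard part of $u$. When $F\ne\emptyset$, they are tight and we may assume that every edge has been split. Follow these splits in $G$, sending the ends of $F$ to the heavier branches. By Lemmas~\ref{follow} and~\ref{tighten}, a bounded number of further splits gives an admissible track. Its size on $K'$ is as small as we wish, so we win. This is a contradiction.
\end{proof}

\section{Proof of the main results}\label{main}
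We now iterate the Contraction Theorem and read the words along the cycles of the resulting tracks.

\begin{proof}[Proof of Theorem~\ref{balance}]
Assume first that $k=4$ and that $\alpha$ has rationally independent coordinates. Let $G_0$ be the good rose with trees $(12)(34)$ and $(41)(23)$. Give the letter $a$ the weight $\alpha_a$ and the value $e_a-\alpha$, where $e_a$ is the $a$th unit vector. Give the other edges the value $0$. This defines a regular flow and a cocycle $u$. The value of a path is the discrepancy vector of the word that it spells.

By Theorem~\ref{contraction} with $F=\emptyset$, there are descendants $G_m$ with cocycles of norm $O(2^{-m})$, such that the passage from $G_0$ to $G_m$ has cost at most an absolute constant $C_1$. Choose a simple cycle in $G_m$, and let $S_m$ be the set of factors of the periodic word spelled by its image.

By Lemma~\ref{acyclic}, the factors of this image form an acyclic set on the alphabet of edges. The first returns to the trunk form a bifix code, so $S_m$ is acyclic by (b).

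A word of length $n$ in $S_m$ is spelled by a suffix of the image of an edge, the image of a path with $O(n+1)$ edges, and a prefix of the image of an edge. So its discrepancy is at most $4C_1+O((n+1)2^{-m})$.

Along a subsequence, the words of each length in $S_m$ stabilize. The limit is an acyclic set with discrepancy at most $C=4C_1$.

An arbitrary probability vector on at most four letters is a limit of vectors as above, after adding zero coordinates. A second limit gives an acyclic set with the same bound $C$. It contains a uniformly recurrent set $S$, which is again acyclic. A letter of frequency $0$ occurs a bounded number of times in the words of $S$, hence not at all. If the $k$ frequencies are rationally independent, then (a) and (c) show that $S$ is a tree set of complexity $(k-1)n+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{torus}]
By subtracting coordinates from one another, which amounts to an automorphism of the torus, we may assume that the translation vector is $(\alpha_1,\alpha_2,\alpha_3)$ with positive coordinates of sum less than $1$. Complete it to a probability vector $\alpha$. Its coordinates are rationally independent by minimality. Let $(X,\sigma)$ be the minimal shift whose language is given by Theorem~\ref{balance}.

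By the Gottschalk--Hedlund theorem~\cite{GH}, there are continuous functions $g_a$ on $X$ with $g_a\circ\sigma-g_a=\alpha_a-1_{[a]}$. Modulo $\Z^3$, the map $(g_1,g_2,g_3)$ is a factor map onto the translation. Finally, a uniformly recurrent tree set which is balanced on letters is balanced on all factors~\cite{BertheCecchi}. So all cylinders are bounded remainder sets.
\end{proof}

The number four is used in an essential way. A rose with four letters is a rotation (Lemma~\ref{existence}), one of three marked points is free at one of two consecutive indices (Lemma~\ref{free}), and the cylinders define a triangle (Proposition~\ref{rankfour}). We leave open the case of five letters or more, and the question whether the shift of Corollary~\ref{torus} can always be chosen measurably isomorphic to the translation.

\begin{thebibliography}{99}
\bibitem{Andrieu} M. Andrieu. Infinite words with very low factor complexity: an introduction to combinatorics on words. arXiv:2603.07816.
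\bibitem{ArnouxRauzy} P. Arnoux and G. Rauzy. Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$. \emph{Bull. Soc. Math. France} 119 (1991).
\bibitem{BertheCecchi} V. Berth\'e and P. Cecchi Bernales. Balancedness and coboundaries in symbolic systems. \emph{Theoret. Comput. Sci.} 777 (2019).
\bibitem{Acyclic} V. Berth\'e, C. De Felice, F. Dolce, J. Leroy, D. Perrin, C. Reutenauer and G. Rindone. Acyclic, connected and tree sets. \emph{Monatsh. Math.} 176 (2015).
\bibitem{BertheLabbe} V. Berth\'e and S. Labb\'e. Uniformly balanced words with linear complexity and prescribed letter frequencies. WORDS 2011, arXiv:1108.3620.
\bibitem{BST} V. Berth\'e, W. Steiner and J. M. Thuswaldner. Multidimensional continued fractions and symbolic codings of toral translations. \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{CFZ} J. Cassaigne, S. Ferenczi and L. Q. Zamboni. Imbalances in Arnoux--Rauzy sequences. \emph{Ann. Inst. Fourier} 50 (2000).
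\bibitem{CLL} J. Cassaigne, S. Labb\'e and J. Leroy. Almost everywhere balanced sequences of complexity $2n+1$. \emph{Mosc. J. Comb. Number Theory} 11 (2022).
\bibitem{FergusonForcade} H. R. P. Ferguson and R. W. Forcade. Generalization of the Euclidean algorithm for real numbers to all dimensions higher than two. \emph{Bull. Amer. Math. Soc.} 1 (1979).
\bibitem{GheeraertLeroy} F. Gheeraert and J. Leroy. $\mathcal S$-adic characterization of minimal dendric shifts. arXiv:2206.00333.
\bibitem{Goldblatt} R. Goldblatt. \emph{Lectures on the Hyperreals}. Springer, 1998.
\bibitem{GH} W. H. Gottschalk and G. A. Hedlund. \emph{Topological Dynamics}. Amer. Math. Soc., 1955.
\bibitem{Kesten} H. Kesten. On a conjecture of Erd\H{o}s and Sz\"usz related to uniform distribution mod $1$. \emph{Acta Arith.} 12 (1966).
\bibitem{Lovasz} L. Lov\'asz. On some connectivity properties of Eulerian graphs. \emph{Acta Math. Acad. Sci. Hungar.} 28 (1976).
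\bibitem{PennerHarer} R. C. Penner and J. L. Harer. \emph{Combinatorics of Train Tracks}. Princeton University Press, 1992.
\bibitem{Fogg} N. Pytheas Fogg and C. No\^us. Symbolic coding of linear complexity for generic translations of the torus, using continued fractions. arXiv:2005.12229.
\bibitem{Rauzy} G. Rauzy. Nombres alg\'ebriques et substitutions. \emph{Bull. Soc. Math. France} 110 (1982).
\bibitem{Tijdeman} R. Tijdeman. On the minimal complexity of infinite words. \emph{Indag. Math.} 10 (1999).
\bibitem{Zorich} A. Zorich. Deviation for interval exchange transformations. \emph{Ergodic Theory Dynam. Systems} 17 (1997).
\end{thebibliography}
\end{document}
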